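\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{Claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tr}{\tilde{r}}

\begin{document}

\title{Entire functions with prescribed measurable dynamics}
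\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The realisation problem of ergodic theory asks which abstract dynamical systems occur as smooth maps, considered with respect to Lebesgue measure. We solve this problem for transcendental entire functions: a nonsingular transformation is measurably conjugate to such a function if and only if it is aperiodic and has countably infinite fibres. In particular, every aperiodic ergodic automorphism describes the statistics of almost every orbit of some entire function. We also obtain an entire function that is mixing for a probability measure equivalent to area, and has an invariant line field.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that $f\colon\C\to\C$ is a transcendental entire function. The \emph{Fatou set} of $f$ is the largest open set on which the iterates $f^n$ form a normal family, and the \emph{Julia set} $J(f)$ is the rest of the plane. Background on these sets can be found in \cite{Ber93}.

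Our subject is the behaviour of almost every orbit with respect to area. Let $(X,\nu)$ be a standard probability space without atoms, and let $T\colon X\to X$ be measurable. We say that $T$ and $f$ are \emph{measurably conjugate} if there is a Borel bijection $\sigma$, between sets of full measure in $\C$ and in $X$, such that $\sigma$ and $\sigma^{-1}$ preserve null sets and $\sigma\circ f=T\circ\sigma$ almost everywhere. Recurrence, ergodicity and the ergodic properties of absolutely continuous invariant measures are all preserved by such a conjugacy.

These properties have mostly been studied in particular families. Lyubich \cite{Lyu87} and Rees \cite{Ree86} showed that the exponential map is not recurrent, and McMullen \cite{McM87} showed that the escaping points of the sine map have positive area. Bock \cite{Boc96} proved that either $J(f)=\C$ and $f$ is recurrent, or almost every orbit in $J(f)$ accumulates only on the postsingular set and at infinity. Under expansion hypotheses there are $\sigma$-finite invariant measures \cite{KU03}, but for Misiurewicz exponential maps these are never finite \cite{DS08,KS08}. In fact, we know of no published example of a transcendental entire function that preserves a probability measure equivalent to area. Eremenko and Lyubich \cite{EL87} constructed a Julia set that contains a wandering set of positive area. By a recent theorem of Prochorov, Rempe and Waterman \cite{PRW26}, the forward orbit of such a set cannot be bounded if $f$ is injective on it.

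The general question behind these results is to decide which transformations are measurably conjugate to a transcendental entire function. This is the \emph{realisation problem}, which goes back to von Neumann \cite{vN32}, for this class of maps. For diffeomorphisms of compact manifolds, many systems have been realised by the method of Anosov and Katok \cite{AK70}. General realisation theorems are known for homeomorphisms of the torus \cite{LT78}, and for infinite interval exchanges and smooth flows on open surfaces \cite{AOW85}. In those settings a map can be altered on one set and left unchanged elsewhere, which is impossible for an entire function.

There are two evident restrictions. We call $T$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Up to null sets, $X$ is a disjoint union of measurable sets $X_1,X_2,\ldots$ such that each $T\colon X_a\to X$ is a bijection that preserves null sets in both directions.
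\item[(A2)] The periodic points of $T$ form a null set.
\end{enumerate}
By the Lusin--Novikov theorem, (A1) says exactly that, once a null set is discarded, all fibres of $T$ are countably infinite and both images and preimages of null sets are null. Our main result shows that there are no other restrictions.

\begin{thm}\label{thm:main}
A transformation $T$ is measurably conjugate to a transcendental entire function $f$ if and only if it is admissible. In this case $f$ can be chosen so that $J(f)=\C$.
\end{thm}

Note that $T$ need not preserve any measure, and need not be recurrent or ergodic. Invertible systems are not admissible, but they become so once we attach preimages to them. This has the following consequence.

\begin{cor}\label{cor:aut}
Let $\Phi$ be an invertible, ergodic, measure-preserving transformation of a standard probability space without atoms. Then there are a transcendental entire function $f$ with $J(f)=\C$, and an $f$-invariant probability measure $\mu$, absolutely continuous with respect to area, such that $(f,\mu)$ is isomorphic to $\Phi$ and
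\begin{equation}\label{eq:physical}
\frac1n\sum_{j=0}^{n-1}\delta_{f^j(z)}\to\mu\quad\text{weakly, for Lebesgue almost every } z\in\C.
\end{equation}
\end{cor}

For example, $\Phi$ can be any irrational rotation, any odometer, or any Bernoulli shift, even one of infinite entropy. Combining Theorem~\ref{thm:main} with a theorem of Foreman, Rudolph and Weiss \cite{FRW11}, we also find that there are no complete Borel invariants for the measurable dynamics of entire functions.

\begin{cor}\label{cor:borel}
In the topology of locally uniform convergence, the set of measurably conjugate pairs of transcendental entire functions is not a Borel set.
\end{cor}

We obtain $f$ from successive applications of Runge's theorem, as in \cite{EL87}. At each step, orbits that have left the disc on which the map is already fixed are sent back into it, and we follow them by pulling back sets under the current approximant. This technique is used in \cite{PS24} to prescribe the return times of a wandering domain. We combine it with the approximation of measurable maps by maps between small squares, which is familiar from the work of Oxtoby, Ulam and Alpern; see \cite{AP00}. The main difficulty is that Runge's theorem gives no information between the squares, and a single attracting cycle created there would persist in the limit. We prevent this by proving a version of Runge's theorem in which all critical points of the approximating polynomial escape to infinity.

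The construction also allows us to prescribe how $f$ rotates tangent vectors. We write $\T$ for the unit circle.

\begin{thm}\label{thm:phase}
Let $T$ be admissible and let $\gamma\colon X\to\T$ be measurable. Then there are a transcendental entire function $f$ with $J(f)=\C$, a measurable conjugacy $\sigma$ from $f$ to $T$, and a measurable function $v\colon\C\to\T$ such that
\begin{equation}\label{eq:phase}
\frac{f'(z)}{|f'(z)|}\,v(z)=\gamma(\sigma(z))\,v(f(z)),\quad\text{for almost every } z\in\C.
\end{equation}
\end{thm}

When $\gamma\equiv1$, the lines spanned by the vectors $v(z)$ form an \emph{invariant line field} on $J(f)$. Such fields are known not to exist under non-recurrence hypotheses on the singular orbits \cite{GKS04,RvS11}, and those constructed in \cite{EL87} arise from wandering sets. They can nevertheless occur when almost every orbit is dense.

\begin{cor}\label{cor:gauss}
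There is a transcendental entire function $f$ with $J(f)=\C$ that preserves a probability measure equivalent to area, is exact (and so mixing) for this measure, and has an invariant line field defined almost everywhere in $\C$.
\end{cor}

\begin{remark}
We have no control over the growth of our functions, and we do not know which systems are realised by functions of finite order. The proof uses the non-compactness of the plane, and says nothing about the realisation problem on compact manifolds.
\end{remark}

\section{Preliminaries}

\subsection{Notation}
We write $D(a,r)$ for the open disc with centre $a$ and radius $r$. For $A\subset\C$, we write $\interior A$ for its interior and $|A|$ for its area; $\one_A$ denotes both its indicator function and the restriction of area to $A$. We let $m$ be normalised spherical area. A \emph{block} is a finite union of pairwise disjoint closed squares, and a function on a block is \emph{piecewise affine} if it has the form $z\mapsto\lambda z+b$, with $\lambda\neq0$, on each square.

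All sets are measurable, and statements about measurable maps are understood up to null sets. If $A$ is a subset of $(\C,m)$ or of $(X,\nu)$, then $M(A)$ is the space of absolutely continuous complex measures carried by $A$, with the total variation norm. It is a separable Banach space, isometric to $L^1(A)$.

\subsection{Maps with phases}
Let each of $Y$ and $Y'$ be one of the spaces $\C$ and $X$. By a \emph{map} $\alpha$ from $Y$ to $Y'$ we mean a measurable function, defined on a subset $\dom\alpha$ of $Y$, under which preimages of null sets are null, together with a measurable function $\omega_\alpha\colon\dom\alpha\to\T$, called its \emph{phase}. The phase of a composition $\beta\circ\alpha$ is $(\omega_\beta\circ\alpha)\cdot\omega_\alpha$, and an equality of maps includes the equality of their phases. Holomorphic functions $g$ will be nowhere locally constant, and always have the phase $g'/|g'|$. The phases are needed only for Theorem~\ref{thm:phase}.

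A map $\alpha$ defines an operator $\alpha_*\colon M(Y)\to M(Y')$, of norm at most one, by
\[
\alpha_*\mu(B)=\int_{\alpha^{-1}(B)}\omega_\alpha\,d\mu,
\]
and $(\beta\circ\alpha)_*=\beta_*\alpha_*$. This operator determines $\omega_\alpha\cdot(\one_B\circ\alpha)$ for each $B$, and so it determines $\alpha$. We write $\alpha_k\to\alpha$ if $\|\alpha_{k*}\mu-\alpha_*\mu\|\to0$ for every $\mu\in M(Y)$. Since $M(Y)$ is separable, this is convergence in a metric, which we fix.

An \emph{embedding} is an injective map that sends null sets to null sets. If $\alpha$ is an embedding with domain $A$, then $\alpha_*$ is an isometry from $M(A)$ onto $M(\alpha(A))$, and $\alpha^{-1}$ is an embedding with phase $\overline{\omega_\alpha}\circ\alpha^{-1}$. By the isomorphism theorem for standard measure spaces, any set of positive measure can be embedded onto any other. We need the following form of the Banach--Lamperti theorem; see \cite{Lam58} and \cite[Chapter~15]{Roy88}.

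\begin{thm}\label{thm:lamperti}
Every surjective linear isometry $M(\C)\to M(X)$ equals $\sigma_*$ for some embedding $\sigma$ of $\C$ onto $X$.
\end{thm}

We say that a sequence of maps $(g_k)$ \emph{imitates} an embedding $\alpha$ if there are sets $G_k\subset\dom\alpha\cap\dom g_k$ such that each $g_k|_{G_k}$ is an embedding, and $g_k|_{G_k}\to\alpha$.

\begin{lem}\label{lem:calculus}
\leavevmode
\begin{enumerate}[(a)]
\item\label{it:comp} If $\alpha_k\to\alpha$ and $\beta_k\to\beta$, then $\beta_k\circ\alpha_k\to\beta\circ\alpha$. In particular, $\alpha_k|_{A_k}\to\alpha|_A$ if the measure of $A_k\triangle A$ tends to zero, and $\alpha_k|_{\alpha_k^{-1}(B)}\to\alpha|_{\alpha^{-1}(B)}$ for every set $B$.
\item\label{it:glue} Let $\alpha$ be an embedding whose domain is a countable disjoint union of sets $A_i$. If $(g_k)$ imitates each $\alpha|_{A_i}$, then it imitates $\alpha$.
\item\label{it:holo} Suppose that holomorphic functions $g_k$ converge locally uniformly to $g$ on an open set $U$. Then $g_k|_U\to g|_U$ as maps, and $(g_k)$ imitates $g|_A$ for every $A\subset U$ on which $g$ is injective.
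\end{enumerate}
\end{lem}

\begin{proof}
The first statement in \eqref{it:comp} holds because all the operators have norm at most one. The others follow by composing with the identity maps of $A_k$ and of $B$.

For \eqref{it:glue}, let $G_{i,k}\subset A_i$ be the sets given by the hypothesis. By \eqref{it:comp}, we may shrink them so that $g_k(G_{i,k})\subset\alpha(A_i)$. Then the restriction of $g_k$ to $\bigcup_iG_{i,k}$ is an embedding. The associated operators converge to $\alpha_*$ on each $M(A_i)$, and these spaces span a dense subspace of $M(\dom\alpha)$.

For \eqref{it:holo}, cover the non-critical points of $g$ by countably many discs $\Delta$ such that $g$ is univalent near $\overline\Delta\subset U$. For large $k$, the function $g_k$ is univalent on a given $\Delta$. If $\mu$ has a continuous density $u$ with compact support in $\Delta$, then $g_{k*}\mu$ has density $(u\,g_k'|g_k'|^{-3})\circ(g_k|_\Delta)^{-1}$. These densities have uniformly bounded supports and converge uniformly to the density of $g_*\mu$. Such measures $\mu$ span a dense subspace of $M(U)$, which proves the first statement. The second now follows from \eqref{it:comp} and \eqref{it:glue}.
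\end{proof}

\begin{lem}\label{lem:squares}
Let $\alpha$ be an embedding from $\C$ to $\C$ whose domain $A$ lies in an open set $\Omega$. Then $\alpha$ is a limit of piecewise affine embeddings defined on blocks in $\Omega$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:calculus}\eqref{it:comp}, we may assume that $A$ and $\alpha(A)$ are bounded. Let $u$ be the modulus of the density of $\alpha_*\one_A$, so that $0<u<\infty$ on $\alpha(A)$. Fix a finite partition $\mathcal P$ of $A$ and $\eps\in(0,1)$. Choose disjoint sets $A_1,\ldots,A_p$ of positive area, each inside a cell of $\mathcal P$, that cover $A$ apart from a set of area less than $\eps$, and on each of which $\omega_\alpha$ and $\log u\circ\alpha$ vary by less than $\eps$. Let $\omega_i$ be a value of $\omega_\alpha$ on $A_i$, and set $B_i=\alpha(A_i)$ and $\kappa_i=|A_i|/|B_i|$. Since $\kappa_i$ is the mean of $u$ over $B_i$,
\[
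\|\alpha_*\one_{A_i}-\omega_i\kappa_i\one_{B_i}\|\le3\eps|A_i|.
\]

By regularity of area, for any $\eta>0$ there are disjoint bounded open sets $U_i\subset\Omega$, and disjoint bounded open sets $V_i$, with $|U_i\triangle A_i|<\eta$ and $|V_i\triangle B_i|<\eta$. Set $\lambda_i=\omega_i\kappa_i^{-1/2}$. As $s\to0$, a square grid of mesh $s$ has $(|U_i|+o(1))/s^2$ squares in $U_i$, and its image under multiplication by $\lambda_i$ has $(\kappa_i|V_i|+o(1))/s^2$ squares in $V_i$. Pair off as many of these squares as possible, map each to its partner by a function $z\mapsto\lambda_iz+b$, and shrink the squares slightly to make them disjoint. This defines a piecewise affine embedding $g$.

Since $|A_i|=\kappa_i|B_i|$, we can make $\|g_*\one_{A_i}-\omega_i\kappa_i\one_{B_i}\|$ and $|\dom g\setminus A|$ arbitrarily small, by taking first $\eta$ and then $s$ small. Hence we can arrange that $|\dom g\setminus A|<\eps$ and that
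\[
\|g_*\one_P-\alpha_*\one_P\|\le3\eps|A|+3\eps,\quad\text{for all } P\in\mathcal P.
\]
The result follows by letting $\eps\to0$ along a refining sequence of partitions that generates the Borel subsets of $A$.
\end{proof}

\subsection{Polynomials and entire functions}
A compact set is \emph{full} if its complement is connected. We use the classical theorems of Runge and of Hilbert; for the latter see \cite[Theorem~5.5.8]{Ran95}.

\begin{thm}\label{thm:runge}
Let $Q\subset\C$ be a full compact set, and let $U$ be a neighbourhood of $Q$. Then every holomorphic function on $U$ is a uniform limit of polynomials on $Q$. Moreover, there is a non-constant polynomial $h$ such that $Q\subset\{|h|<1\}$ and $\{|h|\le1\}\subset U$.
\end{thm}

For $r>0$, let $\mathcal S_r$ be the set of polynomials $f$ of degree at least two such that $|f(z)|\ge2|z|$ for $|z|\ge r$, and such that the orbit of every critical point tends to infinity. Such a polynomial is hyperbolic, and its points with bounded orbits form its Julia set, which has zero area; see \cite[Sections~III.4 and~V.2]{CG93}. Thus
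\begin{equation}\label{eq:exit}
\text{if } f\in\mathcal S_r,\text{ then almost every orbit of } f \text{ leaves } \overline{D(0,r)}.
\end{equation}

\begin{lem}\label{lem:branches}
If $f$ is a polynomial of degree $d\geq 1$, then $\C$ can be partitioned into $d$ sets on each of which $f$ is injective. Every transcendental entire function is admissible.
\end{lem}

\begin{proof}
Order each fibre of $f$ by modulus and then by argument in $[0,2\pi)$, and let $H_a$ be the Borel set of points that are in position $a$ in their fibre. Then $f|_{H_a}$ is an embedding, and the first statement follows. If $f$ is transcendental, then each $f(H_a)$ omits at most one point, by Picard's theorem. Also, $f$ has only countably many periodic points.
\end{proof}

Finally, we need a weak form of Rokhlin's lemma, whose proof we include.

\begin{lem}\label{lem:rokhlin}
If $T$ is admissible and $\eps>0$, then there is a set $E\subset X$ with $\nu(E)<\eps$ that meets almost every forward orbit of $T$.
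\end{lem}

\begin{proof}
Let $\delta\in(0,1)$, and choose $n$ with $(1-\delta)^n<\delta$. For almost every $x$, the points $x,T(x),\ldots,T^{n-1}(x)$ are distinct. So there is a finite partition of $X$ such that these points lie in distinct cells, for all $x$ outside a set of measure less than $\delta$. Form a random set by including each cell independently with probability $\delta$. The expected measure of this set is $\delta$, and the expected measure of the set of points whose orbits miss it is less than $2\delta$. Hence there is a set $E_\delta$ for which both measures are less than $3\delta$. Take the union of the sets $E_\delta$ over a sequence of values of $\delta$ with sum less than $\eps/3$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:phase}}

\subsection{Approximation with escaping critical points}
Let $Q$ be a finite union of pairwise disjoint closed discs and squares, and let $g$ be holomorphic near $Q$. We say that $g$ is \emph{transient} on $Q$ if the following hold.
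\begin{enumerate}
\item[(T1)] For each $z\in\partial Q$ there is $n\ge1$ such that $g^j(z)\in\interior Q$ for $1\le j<n$, and $g^n(z)\notin Q$.
\item[(T2)] The orbit of each critical point of $g$ in $Q$ leaves $Q$.
\end{enumerate}

\begin{lem}\label{lem:shift}
Suppose that $Q\subset D(0,r)$ and that $g$ is transient on $Q$. Then there is a sequence of polynomials in $\mathcal S_r$ that converges to $g$ uniformly on a neighbourhood of $Q$.
\end{lem}

\begin{proof}
The set $Q$ is full. Apply Theorem~\ref{thm:runge} to obtain $h$ such that $|h|<1$ on $Q$, and such that $L=\{|h|\le1\}$ lies in a small neighbourhood of $Q$. After multiplying $h$ by a constant slightly larger than one, we may assume that $h'\neq0$ on $\Gamma=\{|h|=1\}$. If the neighbourhood is small enough, then $L\subset D(0,r)$, the function $g$ is holomorphic near $L$, all its critical points in $L$ belong to $Q$, and it has the following property.
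\begin{enumerate}
\item[($*$)] If $z\in\Gamma$, or if $z\in L$ is a critical point of $g$, then there is $n\ge1$ such that $|h(g^j(z))|<1$ for $1\le j<n$, and $|h(g^n(z))|>1$.
\end{enumerate}
Indeed, $\partial Q$ is covered by finitely many open sets on each of which (T1) holds with a fixed $n$, and with $g^n$ staying at a positive distance from $Q$. These sets cover $\Gamma$ when $L$ is close to $Q$. The finitely many critical points are dealt with by (T2).

The sublevel sets of $|h|$ are full, so $g$ is a uniform limit of polynomials on a neighbourhood of $L$. Let $q$ be such a polynomial. If it is close enough to $g$, then its critical points in $L$ are close to those of $g$. Since $\Gamma$ is compact, ($*$) then holds with $q$ in place of $g$. Fix such a $q$, and set
\[
p_N=q+h^N.
\]
Then $p_N\to q$ locally uniformly on $\{|h|<1\}$, and so it suffices to show that $p_N\in\mathcal S_r$ for all large $N$.

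Let $F\subset\{|h|>1\}$ be closed in $\C$. Then $\inf_F|h|>1$, and $|q(z)|+2|z|+r$ is bounded on $F$ by a fixed power of $|h(z)|$. Hence, for all large $N$,
\begin{equation}\label{eq:large}
|p_N(z)|\ge2|z|+r,\quad\text{for } z\in F.
\end{equation}
In particular this holds for $|z|\ge r$, and all such points escape under $p_N$.

Suppose that, for infinitely many $N$, the polynomial $p_N$ has a critical point $\zeta_N$ with bounded orbit. This orbit lies in $D(0,r)$, and so we may assume that $\zeta_N\to\zeta$. By \eqref{eq:large}, we have $|h(\zeta)|\le1$. If $|h(\zeta)|<1$, then $q'(\zeta)=0$ and $p_N(\zeta_N)\to q(\zeta)$. If $\zeta\in\Gamma$, then the equation $p_N'(\zeta_N)=0$ gives
\[
h(\zeta_N)^N=-\frac{h(\zeta_N)\,q'(\zeta_N)}{N\,h'(\zeta_N)}\to0,
\]
and again $p_N(\zeta_N)\to q(\zeta)$. In both cases ($*$) applies to $q$ and $\zeta$, and shows that $p_N^n(\zeta_N)\to q^n(\zeta)$ for some $n$ with $|h(q^n(\zeta))|>1$. By \eqref{eq:large}, $|p_N^{n+1}(\zeta_N)|\ge r$ for large $N$, which is a contradiction.
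\end{proof}

Next we show that transience can be achieved by discarding little more than the points that never leave.

\begin{lem}\label{lem:trim}
Let $f\in\mathcal S_r$, let $K=\overline{D(0,r)}$, and let $P$ be a block disjoint from $K$. Suppose that $g$ equals $f$ on $K$ and is piecewise affine on $P$, and let $\Lambda$ be the set of points whose orbits under $g$ never leave $K\cup P$. Then for each $\eps>0$ there is a block $P'\subset P$ such that $m(P\setminus(P'\cup\Lambda))<\eps$ and $g$ is transient on $K\cup P'$. Moreover, the points at which the orbits in \textup{(T1)} and \textup{(T2)} first leave $K\cup P'$ lie in a compact null set.
\end{lem}

\begin{proof}
For $j\ge1$, let $V_j$ be the set of $z\in\interior P$ such that $g^i(z)\in\interior(K\cup P)$ for $i<j$, and $g^j(z)\notin K\cup P$. These sets are open and disjoint, and they cover $P\setminus\Lambda$ up to a null set. Choose $n$ so that $\sum_{j>n}m(V_j)<\eps/2$. Let $C$ be the finite set of points at which the orbits of the critical points of $f$ in $K$ first leave $K$.

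We choose blocks $W_n,W_{n-1},\ldots,W_1$, in this order. Once $W_i$ has been chosen for all $i>j$, the set
\[
F_j=C\cup f(\partial K)\cup\bigcup_{j<i\le n}\ \bigcup_{l=1}^ig^l(\partial W_i)
\]
is compact and null. For $j\geq1$, we can therefore choose a block $W_j\subset V_j\setminus F_j$ with $m(V_j\setminus W_j)<\eps/(2n)$. Set $P'=W_1\cup\dots\cup W_n$.

Both $C$ and $f(\partial K)$ are disjoint from $K\cup P'$. This gives (T2), and also (T1) on $\partial K$. If $z\in\partial W_i$, let $l\ge1$ be least such that $g^l(z)\notin\interior K$. Either $l=i$ and $g^l(z)\notin K\cup P$, or $l<i$ and $g^l(z)\in V_{i-l}\setminus W_{i-l}$. In both cases $g^l(z)\notin K\cup P'$, which gives (T1). All the exit points lie in $F_0$.
\end{proof}

\subsection{Setting and idea of proof}
For the rest of this section we fix an admissible transformation $T$, and give it the phase $\gamma$. Let $\tau_a\colon X\to X_a$ be the inverse of the embedding $T|_{X_a}$. A \emph{stage} is a triple $(f,r,\sigma)$, where $f\in\mathcal S_r$ and $\sigma$ is an embedding of the whole plane into $X$ such that
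\begin{equation}\label{eq:stage}
\sigma\circ f=T\circ\sigma\quad\text{on }\overline{D(0,r)}.
\end{equation}

Roughly speaking, we pass from one stage to the next as follows. First we change $\sigma$ on a small set so that it becomes surjective. This turns $T$ into a measurable map of the plane, which agrees with $f$ on most of the disc. We then imitate this map on a larger disc by a polynomial whose critical points escape. Finally, we rebuild the embedding by pulling back under the new polynomial. On the small set where the polynomial does not resemble $T$, we use inverse branches $\tau_a$ that have not been used elsewhere. The next lemma carries out this last step.

\begin{lem}\label{lem:pullback}
Let $f\in\mathcal S_r$, let $K=\overline{D(0,r)}$, and let $k\ge0$. Suppose that $\rho$ is an embedding of $\C\setminus K$ into $X_1\cup\dots\cup X_{k+1}$, and that $G_1,\ldots,G_k$ are disjoint subsets of $K$ on each of which $f$ is injective. Then there is a stage $(f,r,\sigma)$ such that $\sigma=\rho$ on $\C\setminus K$ and, for $1\le a\le k$,
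\begin{equation}\label{eq:rule}
\sigma=\tau_a\circ\sigma\circ f\quad\text{on }\{z\in G_a:\tau_a(\sigma(f(z)))\notin\rho(\C\setminus K)\}.
\end{equation}
\end{lem}

\begin{proof}
Partition $K$ into sets $H_1,\ldots,H_d$ on which $f$ is injective. By \eqref{eq:exit}, we can define $\sigma$ by induction on the time at which an orbit leaves $K$. Outside $K$, set $\sigma=\rho$. Suppose that $z\in K$ and that $\sigma$ is already defined at $f(z)$. If $z$ belongs to one of the sets in \eqref{eq:rule}, define $\sigma$ at $z$ by that formula. Otherwise, set $\sigma=\tau_{k+1+i}\circ\sigma\circ f$ at $z$, where $z\in H_i$. Then \eqref{eq:stage} holds, and the plane is divided into countably many sets on each of which $\sigma$ is a composition of embeddings.

It remains to show that $\sigma$ is injective. Suppose that $\sigma(z)=\sigma(w)$. By construction, $\sigma(K)$ is disjoint from $\rho(\C\setminus K)$. So either both points lie outside $K$, in which case $z=w$, or both lie in $K$. In the second case the same branch $\tau_b$ was used at both points, and hence $\sigma(f(z))=\sigma(f(w))$. By induction on the exit time of $z$, we have $f(z)=f(w)$. The two points both lie in $G_b$ or both lie in $H_{b-k-1}$, and so $z=w$.
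\end{proof}

Both theorems are consequences of the following inductive step.

\begin{proposition}\label{prop:step}
Let $(f,r,\sigma)$ be a stage, let $\mathcal M\subset M(\C)$ be finite, let $\xi\in M(X)$, let $\Delta$ be an open disc, and let $\eps>0$. Then there is a stage $(\tilde f,\tr,\tilde\sigma)$, with $\tr\ge r+1$, such that
\begin{enumerate}[(a)]
\item\label{it:close} $|\tilde f-f|<\eps$ on $\overline{D(0,r)}$;
\item\label{it:julia} $J(\tilde f)\cap\Delta\neq\emptyset$;
\item\label{it:cauchy} $\|\tilde\sigma_*\mu-\sigma_*\mu\|<\eps$ for all $\mu\in\mathcal M$;
\item\label{it:onto} $\|\tilde\sigma_*\mu'-\xi\|<\eps$ for some $\mu'\in M(\C)$.
\end{enumerate}
\end{proposition}

We first deduce the theorems, and then prove the proposition.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:phase}, using Proposition~\ref{prop:step}]
Admissibility is preserved by measurable conjugacy, and so it is necessary by Lemma~\ref{lem:branches}. It remains to prove Theorem~\ref{thm:phase}.

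Let $f_0(z)=z^2+3$ and $r_0=3$, so that $f_0\in\mathcal S_{r_0}$. Lemma~\ref{lem:pullback}, with $k=0$, gives a stage $(f_0,r_0,\sigma_0)$. Choose dense sequences $(\mu_n)$ in $M(\C)$ and $(\xi_n)$ in $M(X)$, and discs $(\Delta_n)$ that form a base for the topology of $\C$. For $n\ge1$, apply the proposition to the stage $(f_{n-1},r_{n-1},\sigma_{n-1})$, with
\[
\mathcal M=\{\mu_1,\ldots,\mu_n,\mu_1',\ldots,\mu_{n-1}'\},\qquad \xi=\xi_n,\qquad\Delta=\Delta_n,\qquad\eps=\eps_n,
\]
to obtain a stage $(f_n,r_n,\sigma_n)$ and a measure $\mu_n'$. Here $\eps_1=1$, and $\eps_{n+1}\le\eps_n/2$ is chosen as follows. By \eqref{it:julia}, $f_n$ has a repelling periodic point in $\Delta_n$, whose orbit lies in $D(0,r_n)$. We take $\eps_{n+1}$ so small that every entire function within $2\eps_{n+1}$ of $f_n$ on $\overline{D(0,r_n)}$ also has a repelling periodic point in $\Delta_n$.

By \eqref{it:close}, the functions $f_n$ converge locally uniformly to an entire function $f$, and $|f-f_n|\le2\eps_{n+1}$ on $\overline{D(0,r_n)}$. So the repelling periodic points of $f$ are dense in the plane. In particular, $f$ is not constant and $J(f)=\C$.

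By \eqref{it:cauchy}, the isometries $\sigma_{n*}$ converge on a dense subset of $M(\C)$. Hence they converge at every point of $M(\C)$ to a linear isometry $I\colon M(\C)\to M(X)$. By \eqref{it:cauchy} and \eqref{it:onto}, we have $\|I\mu_n'-\xi_n\|\le2\eps_n$. The range of $I$ is therefore dense, and it is also closed. By Theorem~\ref{thm:lamperti}, $I=\sigma_*$ for an embedding $\sigma$ of $\C$ onto $X$.

By Lemma~\ref{lem:calculus}, $\sigma_n\circ f_n\to\sigma\circ f$ and $T\circ\sigma_n\to T\circ\sigma$. Since $r_n\to\infty$, it follows from \eqref{eq:stage} that $\sigma\circ f=T\circ\sigma$. Thus $\sigma$ is a measurable conjugacy. By (A1), almost every point has infinitely many preimages under $f$, and so $f$ is transcendental. Finally, the equality of the phases reads
\[
\omega_\sigma(f(z))\,\frac{f'(z)}{|f'(z)|}=\gamma(\sigma(z))\,\omega_\sigma(z),
\]
which is \eqref{eq:phase} with $v=1/\omega_\sigma$.
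\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
Let $K=\overline{D(0,r)}$. By \eqref{eq:exit}, almost every orbit of $f$ leaves $K$ without meeting $\partial K$. So there are a disc $\Delta'\subset\Delta$ and $\ell\ge0$ such that $f^i(\Delta')\subset\interior K$ for $0\le i<\ell$, while the bounded open set $O=f^\ell(\Delta')$ is disjoint from $K$. Choose $\tr\ge r+1$ with $O\subset D(0,\tr)$, fix $z_0\in O$, and set
\[
\tK=\overline{D(0,\tr)}\quad\text{and}\quad\Omega=D(0,\tr)\setminus(K\cup\{z_0\}).
\]
We begin by making the embedding surjective.

\begin{Claim}\label{cl:onto}
There are sets $Z'\subset Z\subset\C$ and an embedding $\pi$ of $Z$ onto $X$ such that the following hold, where $S=\pi^{-1}\circ T\circ\pi\colon Z\to Z$.
\begin{itemize}
\item $\pi=\sigma$ on $Z'$, and $|\mu|(\C\setminus Z')<\eps/3$ for all $\mu\in\mathcal M$;
\item $S=f$ on $Z\cap K$;
\item almost every orbit of $S$ leaves $\tK$.
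\end{itemize}
\end{Claim}

\begin{subproof}
Take $R\ge\tr$ with $f(K)\subset D(0,R)$, and let $E\subset X$ be given by Lemma~\ref{lem:rokhlin}. Let $N$ be the set of $z\in\C$ for which there is $j\ge0$ such that $f^i(z)\in K$ for $0\le i<j$, and $\sigma(f^j(z))\in E$. For each fixed $j$, the measure of $(\sigma\circ f^j)^{-1}(E)$ tends to zero with $\nu(E)$. Together with \eqref{eq:exit}, this shows that $m(N)\to0$ as $\nu(E)\to0$. Set
\[
Z'=\overline{D(0,R)}\setminus N\quad\text{and}\quad Z=Z'\cup\{|z|>R\}.
\]
If $R$ is large and $\nu(E)$ is small, then $|\mu|(\C\setminus Z')<\eps/3$ for all $\mu\in\mathcal M$.

The set $X\setminus\sigma(Z')$ has positive measure, since it contains $\sigma(\{|z|>R\})$. Let $\pi$ equal $\sigma$ on $Z'$, and let it embed $\{|z|>R\}$ onto $X\setminus\sigma(Z')$. If $z\in Z\cap K$, then both $z$ and $f(z)$ lie in $Z'$, and so the second statement follows from \eqref{eq:stage}. Since $\sigma(Z')$ misses $E$, we have $\pi^{-1}(E)\subset\{|z|>R\}$, which gives the third.
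\end{subproof}

We partition $Z$ in two ways. For $j\ge0$, let $Z^j$ be the set of points of $Z$ whose orbits under $S$ first leave $\tK$ at time $j$. Thus $Z^0=Z\setminus\tK$, and $S(Z^j)\subset Z^{j-1}$ for $j\ge1$. For $a\ge1$, let
\[
Z_a=\tK\cap\pi^{-1}(X_a).
\]
Then $S|_{Z_a}$ is an embedding, and
\begin{equation}\label{eq:branch}
\pi=\tau_a\circ\pi\circ S\quad\text{on } Z_a.
\end{equation}

\begin{Claim}\label{cl:affine}
There are blocks $P_k\subset\Omega$ and maps $g_k$ on $K\cup P_k$, equal to $f$ on $K$ and piecewise affine on $P_k$, such that $(g_k)$ imitates $S|_{Z_a}$ for every $a$. Moreover, if $\Lambda_k$ is the set of points whose orbits under $g_k$ never leave $K\cup P_k$, then $m(\Lambda_k\cap Z)\to0$.
\end{Claim}

\begin{subproof}
Up to a null set, $Z\cap\Omega$ is a disjoint union of compact sets $C_1,C_2,\ldots$, each of which lies in a single $Z_a$. For each $k$, choose disjoint neighbourhoods of $C_1,\ldots,C_k$ in $\Omega$. In the $i$th of these, Lemma~\ref{lem:squares} gives a piecewise affine embedding within distance $1/k$ of $S|_{C_i}$. Together with $f|_K$, these define $g_k$. Then $(g_k)$ imitates each $S|_{C_i}$, and $g_k=S$ on $Z\cap K$. The first statement follows from Lemma~\ref{lem:calculus}\eqref{it:glue}. Let $G_{a,k}\subset Z_a$ be the sets in the definition of imitation.

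For the second statement, it suffices to show that $m(\Lambda_k\cap Z^j)\to0$ for each $j$. This is clear for $j=0$, since $\Lambda_k\subset\tK$. Suppose that it holds for $j-1$. Fix $a$, let $\mu$ be the restriction of $m$ to $Z^j\cap Z_a$, and write $\alpha_k=g_k|_{G_{a,k}}$. Since $\alpha_k$ and $S|_{Z_a}$ are embeddings,
\[
\mu(G_{a,k})=\|\alpha_{k*}\mu\|\to\|S_*\mu\|=\|\mu\|.
\]
Since $g_k(\Lambda_k)\subset\Lambda_k$ and $S_*\mu\in M(Z^{j-1})$, we also have
\[
\mu(\Lambda_k\cap G_{a,k})\le|\alpha_{k*}\mu|(\Lambda_k)\le|S_*\mu|(\Lambda_k)+\|\alpha_{k*}\mu-S_*\mu\|\to0.
\]
Hence $m(\Lambda_k\cap Z^j\cap Z_a)\to0$ for each $a$, and the induction is complete.
\end{subproof}

We now replace the maps $g_k$ by polynomials.

\begin{Claim}\label{cl:poly}
There are polynomials $p_k\in\mathcal S_{\tr}$ such that $p_k\to f$ uniformly on $K$, each $J(p_k)$ meets $\Delta$, and $(p_k)$ imitates $S|_{Z_a}$ for every $a$.
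\end{Claim}

\begin{subproof}
Apply Lemma~\ref{lem:trim} to $g_k$, with error $1/k$, to obtain a block $P_k'$ and a compact null set $F_k$ that contains the exit points. By Claim~\ref{cl:affine}, $m(Z\cap P_k\setminus P_k')\to0$. So, by Lemma~\ref{lem:calculus}\eqref{it:comp}, we may assume that $G_{a,k}\subset K\cup P_k'$ for all $a$ and $k$.

Since $z_0\notin P_k$, the open set $O\setminus(P_k\cup F_k)$ is not empty. Choose a closed square $B_k$ in it, and extend $g_k$ to $B_k$ as an affine function with $\tK\subset\interior g_k(B_k)$. Then $g_k(\partial B_k)$ misses $\tK$, and $B_k$ misses $F_k$. Hence $g_k$ is transient on
\[
Q_k=K\cup P_k'\cup B_k\subset D(0,\tr).
\]

Fix $k$. By Lemma~\ref{lem:shift}, a sequence of polynomials $p\in\mathcal S_{\tr}$ converges to $g_k$ near $Q_k$. The function $g_k^{\ell+1}$ is holomorphic on the open set $\Delta'\cap f^{-\ell}(\interior B_k)$, and its image there contains the compact set $\tK$. By Hurwitz's theorem, $p^{\ell+1}(\Delta')\supset\tK\supset J(p)$ for all $p$ far enough along the sequence, and then $J(p)$ meets $\Delta$. By Lemma~\ref{lem:calculus}\eqref{it:holo}, the sequence imitates each $g_k|_{G_{a,k}}$.

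We can therefore choose a term $p_k$ of this sequence such that $J(p_k)$ meets $\Delta$, such that $|p_k-f|<1/k$ on $K$, and such that, for each $a\le k$, the restriction of $p_k$ to some subset of $G_{a,k}$ is an embedding within distance $1/k$ of $g_k|_{G_{a,k}}$. The claim follows.
\end{subproof}

From now on, $G_{a,k}\subset Z_a$ denotes the sets for which $p_k|_{G_{a,k}}\to S|_{Z_a}$. Define an embedding $\rho_k$ of $\C\setminus\tK$ as follows. It equals $\pi$ on $Z^0\cap\pi^{-1}(X_1\cup\dots\cup X_k)$, and it embeds the rest of $\C\setminus\tK$ into $X_{k+1}$. Apply Lemma~\ref{lem:pullback} to $p_k$, $\rho_k$ and $G_{1,k},\ldots,G_{k,k}$, to obtain a stage $(p_k,\tr,\pi_k)$.

\begin{Claim}\label{cl:conv}
For every $\mu\in M(Z)$, we have $\pi_{k*}\mu\to\pi_*\mu$.
\end{Claim}

\begin{subproof}
It suffices to prove this for $\mu\in M(Z^j)$, by induction on $j$. It holds for $j=0$, since $\pi_k=\pi$ on sets that increase to $Z^0$.

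Let $j\ge1$. We may assume that $\mu\in M(Z^j\cap Z_a)$ for some $a$. For $k\ge a$, set
\[
\beta_k=\tau_a\circ\pi_k\circ p_k|_{G_{a,k}}\quad\text{and}\quad A_k=\beta_k^{-1}(\pi(Z_a)).
\]
We have $(p_k|_{G_{a,k}})_*\mu\to S_*\mu\in M(Z^{j-1})$. By the inductive hypothesis and \eqref{eq:branch},
\[
\beta_{k*}\mu\to\tau_{a*}\pi_*S_*\mu=\pi_*\mu.
\]
This limit is carried by $\pi(Z_a)$, and so $(\beta_k|_{A_k})_*\mu\to\pi_*\mu$ as well. Comparing norms, we see that $|\mu|(\C\setminus A_k)\to0$.

The image of $\rho_k$ lies in $\pi(Z^0)\cup X_{k+1}$, and so it misses $\pi(Z_a)$. By \eqref{eq:rule}, this means that $\pi_k=\beta_k$ on $A_k$. Hence $\pi_{k*}\mu\to\pi_*\mu$.
\end{subproof}

We take $(\tilde f,\tr,\tilde\sigma)=(p_k,\tr,\pi_k)$ for a large value of $k$. Properties \eqref{it:close} and \eqref{it:julia} of the proposition follow from Claim~\ref{cl:poly}. If $\mu\in\mathcal M$, then Claim~\ref{cl:onto} gives
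\[
\|\pi_{k*}\mu-\sigma_*\mu\|\le\|\pi_{k*}(\mu|_{Z'})-\pi_*(\mu|_{Z'})\|+2\eps/3,
\]
and so \eqref{it:cauchy} follows from Claim~\ref{cl:conv}. Finally, $\pi$ is onto $X$, and so $\xi=\pi_*\mu'$ for some $\mu'\in M(Z)$. Thus \eqref{it:onto} also follows from Claim~\ref{cl:conv}. This completes the proof of Proposition~\ref{prop:step}.\qed

\section{Proofs of the corollaries}

Let $\Phi$ be as in Corollary~\ref{cor:aut}. We may assume that it acts on $[0,1]$ and preserves Lebesgue measure $\lambda$. Let $W$ be the set of finite words in the alphabet $\N$, including the empty word $\emptyset$. Give $X=[0,1]\times W$ the product of $\lambda$ with a fixed probability measure that charges every word, and define
\[
T_\Phi(y,\emptyset)=(\Phi(y),\emptyset)\quad\text{and}\quad T_\Phi(y,aw)=(y,w),\qquad\text{for } a\in\N,\ w\in W.
\]
All fibres of $T_\Phi$ are countably infinite, and null sets are preserved in both directions. Since $\Phi$ is ergodic, its periodic points form a null set. Hence $T_\Phi$ is admissible. Every orbit enters $[0,1]\times\{\emptyset\}$ and stays there. By ergodicity, $\lambda\times\delta_\emptyset$ is therefore the only absolutely continuous invariant probability measure of $T_\Phi$.

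\begin{proof}[Proof of Corollary~\ref{cor:aut}]
Let $f$ and $\sigma$ be given by Theorem~\ref{thm:main} for $T_\Phi$, and let $\mu$ be the image of $\lambda\times\delta_\emptyset$ under $\sigma^{-1}$. Then $\mu$ is invariant, it is equivalent to area on the set $A=\sigma^{-1}([0,1]\times\{\emptyset\})$, and $(f,\mu)$ is isomorphic to $\Phi$. By Birkhoff's theorem, \eqref{eq:physical} holds for almost every $z\in A$. Almost every orbit in the plane enters $A$, and preimages of null sets are null, so \eqref{eq:physical} holds almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:borel}]
In this proof all phases are taken to be $1$, which does not affect the proof of Lemma~\ref{lem:calculus}. The following are Polish spaces: the transcendental entire functions; the ergodic automorphisms of $([0,1],\lambda)$, with the weak topology; and the embeddings $\sigma$ of $\C$ onto $X$, with convergence of both $\sigma$ and $\sigma^{-1}$. By Lemma~\ref{lem:calculus}, the equation $\sigma\circ f=T_\Phi\circ\sigma$ defines a closed subset of their product. So the set $\mathcal R$ of pairs $(\Phi,f)$ such that $f$ is measurably conjugate to $T_\Phi$ is analytic.

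By uniqueness of the invariant measure, $T_\Phi$ and $T_\Psi$ are measurably conjugate if and only if $\Phi$ and $\Psi$ are isomorphic. It follows from Theorem~\ref{thm:main} that $\Phi$ and $\Psi$ fail to be isomorphic if and only if there are functions $f$ and $g$ that are not measurably conjugate, with $(\Phi,f)\in\mathcal R$ and $(\Psi,g)\in\mathcal R$. If measurable conjugacy of entire functions were Borel, then this condition would be analytic, and so isomorphism of ergodic automorphisms would be co-analytic. This is impossible, since that relation is a complete analytic set \cite{FRW11}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
The Gauss map $x\mapsto1/x\bmod1$ of the unit interval has inverse branches $x\mapsto1/(a+x)$, for $a\ge1$, and has countably many periodic points. So it is admissible. It preserves the probability measure $dx/((1+x)\log2)$, and is exact for this measure \cite{Rok61}. Apply Theorem~\ref{thm:phase} with $\gamma\equiv1$, and transfer the measure to the plane by the conjugacy.
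\end{proof}

\begin{thebibliography}{FRW11}

\bibitem[AK70]{AK70} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Ob\v{s}\v{c}. \textbf{23} (1970), 3--36.

\bibitem[AOW85]{AOW85} P.~Arnoux, D.~S. Ornstein and B.~Weiss, \emph{Cutting and stacking, interval exchanges and geometric models}, Israel J. Math. \textbf{50} (1985), 160--168.

\bibitem[AP00]{AP00} S.~Alpern and V.~S. Prasad, \emph{Typical dynamics of volume preserving homeomorphisms}, Cambridge University Press, 2000.

\bibitem[Ber93]{Ber93} W.~Bergweiler, \emph{Iteration of meromorphic functions}, Bull. Amer. Math. Soc. \textbf{29} (1993), 151--188.

\bibitem[Boc96]{Boc96} H.~Bock, \emph{On the dynamics of entire functions on the Julia set}, Results Math. \textbf{30} (1996), 16--20.

\bibitem[CG93]{CG93} L.~Carleson and T.~W. Gamelin, \emph{Complex dynamics}, Springer, 1993.

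\bibitem[DS08]{DS08} N.~Dobbs and B.~Skorulski, \emph{Non-existence of absolutely continuous invariant probabilities for exponential maps}, Fund. Math. \textbf{198} (2008), 283--287.

\bibitem[EL87]{EL87} A.~E. Eremenko and M.~Yu. Lyubich, \emph{Examples of entire functions with pathological dynamics}, J. London Math. Soc. \textbf{36} (1987), 458--468.

\bibitem[FRW11]{FRW11} M.~Foreman, D.~J. Rudolph and B.~Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. \textbf{173} (2011), 1529--1586.

\bibitem[GK\'S04]{GKS04} J.~Graczyk, J.~Kotus and G.~\'Swi\c{a}tek, \emph{Non-recurrent meromorphic functions}, Fund. Math. \textbf{182} (2004), 269--281.

\bibitem[K\'S08]{KS08} J.~Kotus and G.~\'Swi\c{a}tek, \emph{No finite invariant density for Misiurewicz exponential maps}, C. R. Math. Acad. Sci. Paris \textbf{346} (2008), 559--562.

\bibitem[KU03]{KU03} J.~Kotus and M.~Urba\'nski, \emph{Existence of invariant measures for transcendental subexpanding functions}, Math. Z. \textbf{243} (2003), 25--36.

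\bibitem[Lam58]{Lam58} J.~Lamperti, \emph{On the isometries of certain function-spaces}, Pacific J. Math. \textbf{8} (1958), 459--466.

\bibitem[LT78]{LT78} D.~A. Lind and J.-P. Thouvenot, \emph{Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations}, Math. Systems Theory \textbf{11} (1977/78), 275--282.

\bibitem[Lyu87]{Lyu87} M.~Yu. Lyubich, \emph{Measurable dynamics of the exponential}, Siberian Math. J. \textbf{28} (1987), 780--793.

\bibitem[McM87]{McM87} C.~McMullen, \emph{Area and Hausdorff dimension of Julia sets of entire functions}, Trans. Amer. Math. Soc. \textbf{300} (1987), 329--342.

\bibitem[PRW26]{PRW26} N.~Prochorov, L.~Rempe and J.~Waterman, \emph{Absence of bounded-orbit wandering domains}, arXiv:2609.28279.

\bibitem[PS24]{PS24} L.~Pardo-Sim\'on and D.~J. Sixsmith, \emph{Wandering domains with nearly bounded orbits}, Proc. Amer. Math. Soc. \textbf{152} (2024); arXiv:2307.16682.

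\bibitem[Ran95]{Ran95} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem[Ree86]{Ree86} M.~Rees, \emph{The exponential map is not recurrent}, Math. Z. \textbf{191} (1986), 593--598.

\bibitem[Rok61]{Rok61} V.~A. Rokhlin, \emph{Exact endomorphisms of a Lebesgue space}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{25} (1961), 499--530.

\bibitem[Roy88]{Roy88} H.~L. Royden, \emph{Real analysis}, 3rd ed., Macmillan, 1988.

\bibitem[RvS11]{RvS11} L.~Rempe and S.~van Strien, \emph{Absence of line fields and Ma\~n\'e's theorem for nonrecurrent transcendental functions}, Trans. Amer. Math. Soc. \textbf{363} (2011), 203--228.

\bibitem[vN32]{vN32} J.~von Neumann, \emph{Zur Operatorenmethode in der klassischen Mechanik}, Ann. of Math. \textbf{33} (1932), 587--642.

\end{thebibliography}

\end{document}
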